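\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title{Milnor's conjecture and uniformly positive scalar curvature}
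\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which Milnor's conjecture holds under uniformly positive scalar curvature. A complete $4$-manifold with $\Ric\ge0$ and $\Sc\ge1$ has finitely generated fundamental group. If the manifold is open, then either this group is finite, or it is virtually $\Z$ and the universal cover splits a line. In dimension $5$ we construct a complete manifold with positive Ricci curvature and scalar curvature tending to infinity whose fundamental group is the Pr\"ufer $2$-group. Without a scalar curvature bound the conjecture holds exactly up to dimension $3$. So the critical dimension rises by one, and not by the two that Gromov's codimension two principle suggests. The positive result comes from a finiteness theorem for the fundamental group of a manifold with an asymptotic cone of the maximal dimension $n-2$.
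\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A principle going back to Gromov \cite{Gro} says that a complete $n$-manifold of uniformly positive scalar curvature, seen from far away, should look like a space of dimension at most $n-2$. X.~Zhu \cite{Zhu} asked which invariants of manifolds of nonnegative Ricci curvature display this loss of two dimensions. Building on \cite{WXZZ}, and assuming a uniform lower bound for the volume of unit balls, he established it for the dimension of asymptotic cones, the number of linear growth harmonic functions and the first Betti number. The case of volume growth, which is the one Gromov asked about, was settled this year by Ge, Kong--Zhu and Antonelli.

\begin{theorem}[\cite{Ge,KZ,Ant}]\label{thm:volume}
A complete open $n$-manifold, $n\ge3$, with $\Ric\ge0$ and $\Sc\ge1$ satisfies $\vol B_R(p)\le C(n)R^{n-2}$ for all $p$ and $R$.
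\end{theorem}

Here we test the principle on the fundamental group. Milnor \cite{Mil} conjectured that $\pi_1(M)$ is finitely generated whenever $M$ is complete and $\Ric\ge0$. This is true up to dimension $3$ \cite{Liu,Pan}. Bru\`e--Naber--Semola \cite{BNS1,BNS2} disproved it in dimensions $n\ge6$, and Wu--Yan \cite{WY} in dimensions $4$ and $5$. Products of these examples with $\Sp^2$ have uniformly positive scalar curvature and cover all dimensions $n\ge6$. Two dimensions remain, and in both of them the principle predicts finite generation.

\begin{question}\label{ques:main}
Let $M$ be a complete manifold of dimension $4$ or $5$ with $\Ric\ge0$ and $\Sc\ge1$. Is $\pi_1(M)$ finitely generated?
\end{question}

Our first main theorem confirms the prediction in dimension $4$. No lower volume bound and no upper curvature bound is assumed.

\begin{theorem}\label{thm:four}
Let $(M,g)$ be a complete open $4$-manifold with $\Ric_g\ge0$ and $\Sc_g\ge1$. Then $\pi_1(M)$ is finitely generated. More precisely, either $\pi_1(M)$ is finite, or it is virtually $\Z$ and the universal cover splits a line. In particular $\pi_1(M)$ is finite if $\Ric_g>0$ at some point.
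\end{theorem}

Both cases occur, as $\R^2\times\Sp^2$ and $\R\times\Sp^1\times\Sp^2$ show. Finite generation is known under Euclidean volume growth \cite{Li,And}, under linear volume growth \cite{Sor} and related conditions \cite{NPZ}, and in dimension $4$ under Euclidean volume growth of the universal cover \cite{HH}. The last condition is incompatible with $\Sc\ge1$. If $\pi_1(M^4)$ has an element of infinite order, then Theorem \ref{thm:volume} and Anderson's counting argument \cite{And} reduce the problem to linear volume growth. So the real content of Theorem \ref{thm:four} is the exclusion of infinite torsion groups, which are the groups that appear in \cite{BNS1,BNS2,WY}.

The second main theorem shows that the prediction is wrong in dimension $5$.

\begin{theorem}\label{thm:five}
There is a complete $5$-manifold $(M,g)$ with $\Ric_g>0$, $\Sc_g\ge1$ and $\Sc_g(x)\to\infty$ as $x\to\infty$, such that $\pi_1(M)\cong\Z[\frac12]/\Z$.
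\end{theorem}

Hence Milnor's conjecture holds for $n$-manifolds of uniformly positive scalar curvature if and only if $n\le4$.

Theorem \ref{thm:four} is deduced from the next result. It is a codimension two counterpart of the theorem of Li and Anderson that an $n$-dimensional asymptotic cone forces a finite fundamental group.

\begin{theorem}\label{thm:finite}
Let $(M,g)$ be a complete open $n$-manifold, $n\ge3$, with $\Ric_g\ge0$ and $\Sc_g\ge1$. Suppose that $r_i\to\infty$ and that $(r_i^{-1}M,p)$ converges to a space of essential dimension at least $n-2$. If $n\ge6$, suppose also that $\vol B_{r_i}(p)\ge c\,r_i^{n-4}$ for some $c>0$. Then $\pi_1(M)$ is finite.
\end{theorem}

For $n\le5$ the volume inequality is automatic, by the linear lower bound of Calabi and Yau. We do not know whether it can be dropped for $n\ge6$. Zhu \cite{Zhu} asks about the manifolds for which the dimension $h_1(M)$ of the space of linear growth harmonic functions takes the extremal value $n-1$. The same method determines their fundamental groups in every dimension.

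\begin{corollary}\label{cor:harmonic}
Let $(M,g)$ be a complete open $n$-manifold, $n\ge3$, with $\Ric_g\ge0$, $\Sc_g\ge1$ and $h_1(M)=n-1$. Then $\pi_1(M)$ has at most two elements.
\end{corollary}

The example $\R^{n-2}\times\R P^2$ has two.

Let us describe the proofs. Near a regular point of an $(n-2)$-dimensional asymptotic cone, the manifold is sliced by small surfaces. An infinite fundamental group produces large finite groups that act freely on these surfaces, so the surfaces should be tori. The difficulty is that their diameter $\lambda$ may tend to zero. At their own scale the scalar curvature bound is only $\lambda^2$, and it is invisible in any limit space. We therefore use a quantitative obstruction: a Bochner inequality for a weighted harmonic $1$-form whose error is $o(\lambda^2)$. This is done in Section \ref{sec:fibers}.

The example follows the scheme of \cite{BNS1}, in which copies of a manifold are joined, the group is enlarged so as to permute them, and the new action is untwisted near infinity. The group is the one in \cite{WY}. The new problem is to keep a small $2$-sphere through every point, and there is no room for a product factor. Before two copies can be joined, one direction must open up to a definite angle. The radial Ricci curvature pays for this only if the spheres grow, and in successive steps they must grow by unbounded factors. We pay in advance. In a long region with anisotropic power law growth, as in the Kasner metrics, an expanding circle allows the spheres to shrink faster than the angle closes. The construction occupies Section \ref{sec:doubling}, and the main theorems are proved in Section \ref{sec:proofs}.

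\section{Preliminaries and notations}\label{sec:prelim}

Convergence of spaces is pointed Gromov--Hausdorff convergence, equivariant in the sense of \cite{FY} when groups act. We pass to subsequences without comment. We write $r^{-1}M$ for $M$ with distances divided by $r$, and $\avg_B$ for the average over $B$. The essential dimension of a Ricci limit space is the integer $k$ for which almost every point has tangent cone $\R^k$ \cite{CoN}.

\subsection{Splitting maps and slicing}
Assume $\Ric\ge0$. For a harmonic map $u=(u_1,\dots,u_k)$ put
\[
G=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b},\qquad e(u)=\sum_a\big(|\Hess u_a|^2+\Ric(\nabla u_a,\nabla u_a)\big).
\]
The map is \emph{$\eps$-splitting} on $B_r(x)$ if $|\nabla u_a|\le1+\eps$ and the averages of $|G-I|^2$ and $r^2|\Hess u|^2$ over $B_r(x)$ are at most $\eps^2$. We use the following facts from \cite{CC96} and \cite{CN}.
\begin{itemize}
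\item If $|\nabla u|$ is bounded and $\avg|G-I|$ is small on $B_{4r}(x)$, then $u$ is $\eps$-splitting on $B_r(x)$ with $\eps$ small. By Bochner's formula $r^2\avg_{B_r(x)}e(u)$ is small as well.
\item If a limit space splits as $\R^k\times\Sigma$, then on each ball the projection to $\R^k$ is a limit of $\eps_i$-splitting maps with $\eps_i\to0$.
\item Conversely, maps which vanish at the base points and are $\eps_i$-splitting on each fixed ball, with $\eps_i\to0$, converge to the projection of such a splitting.
\end{itemize}
The slicing theorem of Cheeger and Naber requires no lower volume bound.

\begin{theorem}[{\cite[Theorem 1.23]{CN}}]\label{thm:slicing}
For every $\eps>0$ there is $\delta(n,\eps)>0$ with the following property. Let $N^n$ have $\Ric\ge0$ and let $u:B_2(x)\to\R^{n-2}$ be $\delta$-splitting, with $u(x)=0$. Then for all $v\in B_1(0)$ outside a set of measure at most $\eps$, the set $u^{-1}(v)\cap B_1(x)$ is nonempty, and for each of its points $y$ and each $r\le1$ there is an invertible matrix $T_{y,r}$ such that $T_{y,r}u$ is $\eps$-splitting on $B_r(y)$.
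\end{theorem}

\subsection{Limits that split $\R^{n-2}$}\label{subsec:surfaces}
Let $\R^{n-2}\times\Sigma$ be a limit of orientable $n$-manifolds with $\Ric\ge0$, and suppose that $\Sigma$ is not a point. Then $\Sigma$ is an $\mathrm{RCD}(0,2)$ space \cite{Gig}. If it has essential dimension $1$, it is an interval, a circle, a half-line or a line \cite{KL}. Otherwise the convergence is noncollapsed, and $\Sigma$ is a nonnegatively curved Alexandrov surface \cite{LyS} without boundary \cite{CC97}. A compact such surface is homeomorphic to $\Sp^2$, $\R P^2$, a torus or a Klein bottle. A noncompact one is a \emph{plane}, by which we mean that it is homeomorphic to $\R^2$, or a flat cylinder, or a flat M\"obius band. The M\"obius band does not occur, since relatively compact open subsets of a smooth noncollapsed limit embed in the approximating manifolds \cite[Appendix 1]{CC97}.

By Ker\'ekj\'art\'o's theorem \cite{Kol}, a compact group of homeomorphisms of $\Sp^2$ is conjugate to a subgroup of $O(3)$. Applying this to the one-point compactification, we see that a compact group of isometries of a plane has a fixed point.

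\subsection{Scalar curvature and almost parallel frames}
Every vector field satisfies
\begin{equation}\label{eq:yano}
\dv\big(\nabla_XX-(\dv X)X\big)=\Ric(X,X)+\tr(\nabla X\circ\nabla X)-(\dv X)^2 .
\end{equation}
The next lemma is not new. The noncollapsed case is in \cite{Zhu}, and the device of completing a frame by a Hodge dual is the Hodge obstruction of \cite{Ant}.

\begin{lemma}\label{lem:drop}
Let $N^n$ be complete with $\Ric\ge0$ and $\Sc\ge1$. If $s_i\to\infty$ and $(s_i^{-1}N,q_i)$ converges to $\R^{n-2}\times Y$, then $Y$ is a point.
\end{lemma}

\begin{proof}
Otherwise a tangent cone at an interior point of a segment in $Y$ splits $\R^{n-1}$. So there are $\eps$-splitting maps $u:B_{2R}\to\R^{n-1}$ on balls of $N$, with $\eps$ arbitrarily small and $R$ arbitrarily large. Let $X_a=\nabla u_a$ for $a<n$, and let $X_n$ be dual to $*(du_1\wedge\dots\wedge du_{n-1})$. Its sign is irrelevant in \eqref{eq:yano}. Take a cutoff $\chi$ on $B_{2R}$ which equals $1$ on $B_R$, and integrate \eqref{eq:yano} for $\chi X_a$. This gives $\avg_{B_R}\sum_a\Ric(X_a,X_a)\le C(n)R^{-2}$. On at least half of $B_R$ the frame is almost orthonormal, and there the sum is at least $\Sc/2$. This is absurd for large $R$.
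\end{proof}

\section{Free actions on two-dimensional fibers}\label{sec:fibers}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:fiber}
Let $N^n$ be complete and orientable, $n\ge3$, with $\Ric\ge0$ and $\Sc\ge1$. Suppose that $s_i\to\infty$, that $(s_i^{-1}N,q_i)\to\R^{n-2}$, and that $\vol B_{s_i}(q_i)\ge s_i^{n-4}$. Let $\Gamma_i$ be finite groups acting freely by isometries on $N$, such that $\diam(\Gamma_iq_i)=o(s_i)$ and the limit group on $\R^{n-2}$ is trivial. Then $|\Gamma_i|\le2$ for large $i$.
\end{theorem}

We keep these hypotheses throughout the section and put $k=n-2$. Constants $c,C>0$ do not depend on $i$.

\subsection{The scale of the fibers}
We rescale as in \cite{FY,KW}, keeping track of the size of the errors. The quotients $s_i^{-1}(N/\Gamma_i)$ also converge to $\R^k$. Lifting from them, we obtain $\Gamma_i$-invariant splitting maps $u_i$ on $B_{40s_i}(q_i)$, with errors tending to $0$, which converge after rescaling to an isometry. Let $\nu_i$ be the image under $u_i$ of the volume measure of $B_{s_i}(q_i)$. There are $x_i\in B_{s_i}(q_i)$ and $\eps_i\to0$ such that
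\begin{align}
\avg_{B_r(x_i)}\big(|G-I|+s_i^2e(u_i)\big)&\le\eps_i &&(0<r\le2s_i),\label{eq:maximal}\\
\nu_i\big(B_r(u_i(x_i))\big)&\ge c\,(r/s_i)^k\vol B_{s_i}(q_i) &&(0<r\le s_i).\label{eq:density}
\end{align}
Indeed, by the maximal inequality, \eqref{eq:maximal} holds outside a set of relative volume $o(1)$. By the Besicovitch covering theorem in $\R^k$, \eqref{eq:density} holds outside a set of relative volume $C(n)c$. Normalize $u_i(x_i)=0$.

Let $\lambda_i$ be the largest $r\le2s_i$ for which some $z$ with $\dist(z,x_i)=r$ has $|u_i(z)|\le r/2$. It is positive since $du_i$ has a kernel, and $\lambda_i=o(s_i)$. By definition
\begin{equation}\label{eq:proper}
|u_i(z)|>\tfrac12\dist(z,x_i)\qquad\text{if }\lambda_i<\dist(z,x_i)\le2s_i.
\end{equation}
Together with \eqref{eq:density} for $r=\lambda_i/2$ and Bishop's inequality, this gives $C\lambda_i^n\ge\vol B_{\lambda_i}(x_i)\ge c\lambda_i^{n-2}s_i^{-2}$. Hence $\lambda_is_i\ge c$.

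From now on we work in $N_i=\lambda_i^{-1}N$, and write $u_i$ for $u_i/\lambda_i$. There $\Sc\ge\lambda_i^2$. Put $\delta_i^2=\avg_{B_3(x_i)}e(u_i)$. By \eqref{eq:maximal}, $\delta_i^2\le\eps_i\lambda_i^2/s_i^2$, and so
\begin{equation}\label{eq:delta}
\delta_i\to0,\qquad \delta_i=o(\lambda_i^2).
\end{equation}
Also by \eqref{eq:maximal}, $(N_i,x_i)\to\R^k\times D$ and $u_i$ converges to the projection. By \eqref{eq:proper} and the choice of $\lambda_i$, the space $D$ is compact and is not a point.

\subsection{Flat fibers}
The next proof applies Bochner's formula to the first power of the norm of a harmonic form, as in Stern's work \cite{Ste}. This spares us any pointwise estimate near the boundary of the domain.

\begin{lemma}\label{lem:flat}
$D$ is not a circle, a torus or a Klein bottle.
\end{lemma}

\begin{proof}
Suppose it is. We drop the index $i$ and normalize the volume of $B_3(x)$ to be $1$. Put
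\[
\mathcal O=\{z\in B_3(x):|u(z)|<1\},\qquad\psi=1-|u|^2,\qquad\chi=\psi^6=e^{-f}.
\]
By \eqref{eq:proper}, $\mathcal O\subset B_2(x)$, so $\psi=0$ on $\partial\mathcal O$.

\emph{Step 1: a harmonic form.} Fix a Lipschitz map $D\to\R/\Z$ which has degree one on some loop. A partition of unity transplants it to a smooth map $\theta:B_3(x)\to\R/\Z$ with $|d\theta|\le C$. Let $Y$ be the component of $d\theta$ orthogonal to $dC_c^\infty(\mathcal O)$ in $L^2(\mathcal O,\chi)$. Then $Y$ is closed and $\dv(\chi Y)=0$, so $Y$ is smooth. It has the same periods as $d\theta$, and $\int\chi|Y|^2\le C$.

Follow the loop in $\{0\}\times D$ by a closed chain of small balls of $N_i$, whose number and radius do not depend on $i$. Any polygon of minimizing geodesics with one vertex in each ball lies in $\{|u|<1/2\}$, and $Y$ has period $1$ on it. Averaging over the vertices with the segment inequality \cite{CC96} gives $\int_{\{|u|<1/2\}}|Y|\ge c$. In view of the $L^2$ bound, the set
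\begin{equation}\label{eq:E}
\{z\in\mathcal O:|u(z)|<1/2,\ |Y(z)|\ge c\}
\end{equation}
has measure at least $c$, for a suitable $c>0$.

\emph{Step 2: the form is almost parallel.} Let $\Delta_f=\Delta-\nabla_{\nabla f}$. We have $\dv Y=df(Y)$ and
\[
\tfrac12\Delta_f|Y|^2=|\nabla Y|^2+(\Ric+\Hess f)(Y,Y),\qquad
\Hess f=\frac{12}{\psi}\sum_a\big(du_a^2+u_a\Hess u_a\big)+\frac{df^2}{6}.
\]
Put $Q=|\nabla Y|^2+(\dv Y)^2/6$ and $h=(1+|Y|^2)^{1/2}$. The direct sum of $\nabla Y$ and $-\frac16(\dv Y)I_6$ is a trace-free symmetric matrix of size $n+6$ and squared norm $Q$. Therefore $|\nabla h|^2\le(1-\frac1{n+6})Q$. Since $h\Delta_fh=\frac12\Delta_f|Y|^2-|\nabla h|^2$, we get
\[
\Delta_fh\ge\frac1h\Big(\frac Q{n+6}+\Ric(Y,Y)+|du(Y)|^2\Big)-\frac{Ch}\psi|\Hess u|.
\]
Let $\zeta$ be a function of $\psi$ which is $0$ for $\psi\le\tau$ and $1$ for $\psi\ge2\tau$, with derivative at most $C/\tau$. Integrate the inequality against $\zeta^2\chi$. The left side is
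\[
-2\int\chi\zeta\langle\nabla\zeta,\nabla h\rangle\le\int\frac{\zeta^2\chi Q}{2(n+6)h}+C\int\chi h|\nabla\zeta|^2,
\]
and the last integral is at most $C\tau(\int\chi h^2)^{1/2}$. Moreover $\int\psi^5h|\Hess u|\le C\delta$ by the Cauchy--Schwarz inequality. Let $\tau\to0$ and put $Z=Y/h$. Then $|Z|\le1$ and
\begin{equation}\label{eq:Z}
\int\chi\big(|\nabla Z|^2+\Ric(Z,Z)+|du(Z)|^2\big)\le C\delta .
\end{equation}

\emph{Step 3: the last direction.} Let $X$ be dual to $*(du_1\wedge\dots\wedge du_k\wedge Z)$. Then $|X|\le C$ and $|\nabla X|\le C(|\Hess u|+|\nabla Z|)$. Since $X$ is orthogonal to each $\nabla u_a$,
\[
\langle\nabla u_a,\nabla_XX-(\dv X)X\rangle=-\Hess u_a(X,X).
\]
The gradient of $\zeta\chi$ is a combination of the $\nabla u_a$ with coefficients bounded independently of $\tau$. So integrating \eqref{eq:yano} against $\zeta\chi$ and letting $\tau\to0$ yields
\[
\int\chi\Ric(X,X)\le C\int\chi|\nabla X|^2+C\int|\Hess u|\le C\delta .
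\]
By \eqref{eq:maximal} and \eqref{eq:Z}, both $|G-I|$ and $|du(Z)|$ are $o(1)$ on the set \eqref{eq:E}, outside a subset of measure $o(1)$. There the frame $\nabla u_1,\dots,\nabla u_k,Z,X$ has uniformly bounded inverse, so $\Sc$ is at most $C$ times the sum of the Ricci curvatures of its members. Integration gives $\lambda_i^2\le C\delta_i$, contradicting \eqref{eq:delta}.
\end{proof}

\subsection{Spherical fibers}
Apply Theorem \ref{thm:slicing} on $B_6(x_i)$, with errors tending to $0$. By Sard's theorem we can choose, among the values it provides, regular values $v_i\to0$. By \eqref{eq:proper},
\[
F_i=u_i^{-1}(v_i)\cap B_3(x_i)
\]
is a nonempty closed surface, invariant under $\Gamma_i$.

Let $y_i\in F_i$ and $0<t_i\le1$. Then $(t_i^{-1}N_i,y_i)$ subconverges to a space $\R^k\times\Sigma$, which we call a \emph{blow-up}. If $t_i\to0$, this follows by using the matrices $T_{y_i,L_it_i}$ with $L_i\to\infty$ slowly. Two matrices which both make $u_i$ almost splitting on a common ball differ by an almost orthogonal factor. So for $y$ at distance $O(t_i)$ from $y_i$ and $r$ comparable to $t_i$, the maps $t_i^{-1}T_{y,r}(u_i-v_i)$ converge to the same projection, up to $O(k)$. Limits of elements of $\Gamma_i$ preserve this projection, and hence act on $\Sigma$ only.

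\begin{lemma}\label{lem:fill}
In every blow-up, $F_i$ converges to the whole of $\{0\}\times\Sigma$. If $t_i\to0$, then $\Sigma$ is noncompact.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1/2)$. Call $(y,r)\in F_i\times(0,1]$ \emph{bad} if some $z\in B_r(y)$ satisfies
\[
\dist(z,F_i)\ge\eta r,\qquad|T_{y,r}(u_i(z)-v_i)|\le\eta r/10 .
\]
For each large $i$ there are no bad pairs with $r$ very small, because $v_i$ is a regular value and $F_i$ is compact. Suppose there are bad pairs for infinitely many $i$. Choose a bad pair $(y_i,r_i)$ such that no pair of radius $r_i/2$ is bad, and blow up at this pair. The limit $\Sigma'$ of $F_i$ is a nonempty closed subset of $\{0\}\times\Sigma$. Every point of $\Sigma$ at distance less than $1/2$ from $\Sigma'$ is at distance at most $\eta/2$ from it. As $\Sigma$ is connected, all of $\Sigma$ is within $\eta/2$ of $\Sigma'$. But the limit of the points $z$ is within $\eta/10$ of $\{0\}\times\Sigma$ and at distance at least $\eta$ from $\Sigma'$, a contradiction.

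So there are no bad pairs for large $i$. By the same connectedness argument $\Sigma'$ is $\eta$-dense in $\Sigma$ in every blow-up. Since $\eta$ is arbitrary, the first claim follows.

Suppose $t_i\to0$ and $\diam\Sigma<d<\infty$. Let $t_i'$ be the distance from $y_i$ to $F_i\setminus B_{dt_i}(y_i)$. Then $t_i'/t_i\to\infty$. Also $t_i'\to0$, because $F_i$ converges to $D$, which has no isolated point. In the blow-up at $(y_i,t_i')$ the second factor has an isolated point and at least one other point. This is impossible for a length space.
\end{proof}

The following point selection is modeled on the exclusion of codimension two singularities in \cite{CN}.

\begin{lemma}\label{lem:nofix}
Consider a blow-up in which $\Sigma$ is a surface. There are no nontrivial subgroups $H_i\le\Gamma_i$ and points $z_i\in F_i$ at distance $O(t_i)$ from $y_i$ such that $\diam(H_iz_i)=o(t_i)$.
\end{lemma}

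\begin{proof}
Suppose there are. The function $d_i(z)=\diam(H_iz)$ has a positive minimum on $F_i$, since the action is free. Choose $L_i\to\infty$ with $L_id_i(z_i)=o(t_i)$. Starting at $z_i$, pass from a point $z$ to a point $z'\in F_i$ whenever $\dist(z,z')\le L_id_i(z)$ and $d_i(z')<d_i(z)/2$. The process ends at a point $z_i'$ at distance $o(t_i)$ from $z_i$.

Let $\R^k\times\Sigma_1$ be the blow-up at $(z_i',d_i(z_i'))$. The original blow-up is noncollapsed, so this one has Euclidean volume growth by the Bishop--Gromov inequality. Thus $\Sigma_1$ is a plane. The groups $H_i$ converge to a compact group. By Lemma \ref{lem:fill}, all of its orbits in $\Sigma_1$ have diameter at least $1/2$. This contradicts the fixed point property in Section \ref{subsec:surfaces}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
Suppose $|\Gamma_i|\ge3$ for all $i$. By Lemma \ref{lem:flat} there are two cases.

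\emph{Case 1: $D$ is homeomorphic to $\Sp^2$ or $\R P^2$.} Choose subgroups $H_i\le\Gamma_i$ whose order is $4$ or an odd prime. If the orders are bounded, we obtain in the limit an action of one such group on $D$. Its order does not divide the Euler characteristic of $D$, so a nontrivial subgroup has a fixed point. If the orders are primes tending to infinity, the limit is a compact abelian Lie group. Its group of components is a quotient of $H_i$ for large $i$, so it is connected. A topological generator has a fixed point by the Lefschetz theorem. In both situations Lemmas \ref{lem:fill} and \ref{lem:nofix}, with $t_i=1$, give a contradiction.

\emph{Case 2: $D$ is an interval.} The elements of $\Gamma_i$ that are close to the identity on $D$ form a subgroup $H_i$ of index at most $2$. In particular $H_i$ is nontrivial. Let $\mathbb H=\R^k\times[0,\infty)$, pointed on its boundary. The spaces $\R^{n-1}\times K$, where $K$ is a point, a circle or a line, form a compact family which does not contain $\mathbb H$. Fix $\eta>0$ such that none of them is within pointed Gromov--Hausdorff distance $2\eta$ of $\mathbb H$.

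Consider the pairs $(y,r)\in F_i\times(0,1]$ for which $(r^{-1}N_i,y)$ is $\eta$-close to $\mathbb H$ and $\diam(H_iy)\le r$. The infimum of their radii is positive, since $N_i$ is smooth. It tends to $0$, as one sees from points of $F_i$ converging to an endpoint of $D$. Choose such a pair $(y_i,t_i)$ with $t_i$ at most twice the infimum, and blow up.

By Lemma \ref{lem:fill} and the choice of $\eta$, the factor $\Sigma$ is a half-line or a plane. If it is a half-line, the limit of $H_i$ acts trivially on it. Taking $y_i'\in F_i$ converging to its endpoint, we find that $(y_i',t_i/4)$ is one of our pairs for large $i$, contrary to the choice of $t_i$. So $\Sigma$ is a plane. The limit of $H_i$ is compact and therefore has a fixed point. This again contradicts Lemmas \ref{lem:fill} and \ref{lem:nofix}.
\end{proof}

\section{Doubling with thin spheres}\label{sec:doubling}

This section is independent of the previous one. Its goal is Theorem \ref{thm:step}, the inductive step in the construction of the example. We write $\varphi$ for the coordinate on $\Sp^1=\R/2\pi\Z$.

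\begin{definition}
A \emph{block of order $q$} is a compact simply connected $5$-manifold $N$ with $\Ric>0$ and a free isometric action of $\Z_q$, such that a collar of $\partial N$ is $[r_0,r_1]\times\Sp^1\times\Sp^3$ with the metric
\begin{equation}\label{eq:end}
dr^2+a_0^2\,r\,d\varphi^2+\mathsf k,
\end{equation}
where $\mathsf k$ is round, $\partial N=\{r=r_1\}$, and a generator acts on the collar by $\varphi\mapsto\varphi+2\pi/q$. We denote the scalar curvature of $\mathsf k$ by $\Lambda(N)$.
\end{definition}

\begin{theorem}\label{thm:step}
Let $N$ be a block of order $q$ with $\Lambda(N)>\Lambda>0$. Then there is a block $N'$ of order $2q$ with $\Lambda(N')>\Lambda+1$ which contains two disjoint isometric copies of $N$, at distance at least $1$ from $\partial N'$, and has $\Sc>\Lambda$ outside them. The generator of $\Z_{2q}$ exchanges the copies, and its square acts on each as the generator of $\Z_q$.
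\end{theorem}

\subsection{Elementary deformations}\label{subsec:deform}
We shall \emph{round corners} as follows. Suppose a vector-valued function $X(r)$ is smooth on either side of a jump. Suppose that on both sides it satisfies finitely many strict inequalities $-\xi(X)'>\Phi(r,X)$, where $\Phi$ is continuous, $\xi$ is linear and $\xi(X)$ jumps strictly downward. Extend the two branches $X_\pm$ across the jump, and use $(1-\theta)X_-+\theta X_+$ on a very short interval, where $\theta$ is a rescaled smooth step with $\theta'>0$ on $\{0<\theta<1\}$. The inequalities persist. They hold by continuity where $\theta$ is near $0$ or $1$, and elsewhere $-\xi(X)'$ is large. For us $X$ consists of logarithmic derivatives of warping functions. Beyond the corner these functions change only by constant factors arbitrarily close to $1$, so $\Phi$ may depend on them too.

Let $R_\vartheta$ be the rotation of $\Sp^3\subset\R^4$ by the angle $\vartheta$ in the first two coordinates, and let $\iota=R_\pi$.

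\begin{lemma}\label{lem:slow}
\begin{enumerate}
\item Let $\mathsf k_t$, $t\in[0,1]$, be a smooth path of metrics on $\Sp^3$ with $\Ric>0$ and $\Sc>\Lambda$. There is a function $t(r)$, going from $0$ to $1$ on a compact interval arbitrarily far out, such that $dr^2+a_0^2r\,d\varphi^2+\mathsf k_{t(r)}$ has $\Ric>0$ and $\Sc>\Lambda$.
\item Let $\mathsf k$ be round with $\Sc>\Lambda$, and let a generator of $\Z_{2q}$ act on \eqref{eq:end} by $(\varphi,z)\mapsto(\varphi+\pi/q,\iota z)$. The metric can be changed invariantly, arbitrarily far out and keeping $\Ric>0$ and $\Sc>\Lambda$, so that its end is equivariantly isometric to \eqref{eq:end} with the action $(\varphi,z)\mapsto(\varphi+\pi/q,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $dr^2+a_0^2r\,d\varphi^2$ has curvature $1/(4r^2)$.

(1) Take $t=\theta(\eps\log(r/L))$, with $\theta$ a fixed smooth step and $L\ge1$. The Ricci curvatures in the directions of $r$ and $\varphi$ are $(\frac14+O(\eps))r^{-2}$. The block tangent to $\Sp^3$ is $\Ric_{\mathsf k_t}+O(\eps)$, and the mixed entries are $O(\eps/r)$. A small $\eps$ will do.

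(2) Let $V$ generate $R_\vartheta$, and let $\xi=\theta(r/L-1)$ go from $0$ to $1$ on $[L,2L]$. Use the connection metric over the same surface, with fibers $(\Sp^3,\mathsf k)$, for which $\partial_r$ and $\partial_\varphi+q\xi V$ are horizontal. The curvature of the connection is $O(L^{-3/2})$, and its derivative is $O(L^{-5/2})$. By O'Neill's formulas the Ricci tensor differs from that of the product by $O(L^{-5/2})$ on $[L,2L]$, and not at all elsewhere. This is harmless for large $L$. Where $\xi=1$, the coordinate $R_{-q\varphi}z$ on $\Sp^3$ makes the metric a product, and it is fixed by the generator.
\end{proof}

\subsection{The weighted pieces}\label{subsec:weighted}
For a positive function $u$ on a Riemannian manifold with metric $h$, put $g[u]=h+u^2g_{\Sp^2}$. The Ricci tensor of $g[u]$ has no mixed entries. Its base part and its eigenvalue on the fibers are
\[
T[u]=\Ric_h-\frac{2\Hess u}{u},\qquad
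S[u]=\frac1{u^2}-\frac{\Delta u}u-|\nabla\log u|^2=\frac{1-\frac12\Delta(u^2)}{u^2}.
\]
We first construct bases with $T[u]>0$, where $u$ vanishes at the boundary like a small power $\alpha$ of the distance. Similar weights appear in the examples of \cite{CC97,PW}.

\subsubsection*{The radial stages}
For $s\in[0,\pi]$ consider
\[
h=dr^2+b(r)^2ds^2+a(r)^2d\varphi^2,\qquad u=w(r)\sin^\alpha s .
\]
Put $A=a'/a$, $B=b'/b$, $\Omega=w'/w$ and $H=A+B+2\Omega$. We also allow the circle to be absent, in which case $A=0$. In the obvious orthonormal frame, the nonzero entries of $T[u]$ are
\begin{equation}\label{eq:T}
\begin{aligned}
T_{rr}&=-H'-A^2-B^2-2\Omega^2,& T_{\varphi\varphi}&=-A'-AH,\\
T_{ss}&=\frac{2\alpha}{b^2}\big(1+(1-\alpha)\cot^2s\big)-B'-BH,\quad& T_{rs}&=\frac{2\alpha(B-\Omega)\cot s}{b}.
\end{aligned}
\end{equation}
A \emph{stage} is an interval on which $(A,B,\Omega)=(p_a,p_b,p_w)/r$, where the arclength parameter $r>0$ has its own origin. We use six of them. In the last three the circle is absent.
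\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccc|cc}
&p_a&p_b&p_w&r^2T_{rr}&r^2T_{\varphi\varphi}\\\hline
\mathrm{I}&1/2&0&0&1/4&1/4\\
\mathrm{II}&1/5&11/12&-1/10&59/3600&1/60\\
\mathrm{III}&1/5&1/5&1/5&16/25&1/25\\
\mathrm{IV}&&1/5&1/5&12/25&\\
\mathrm{V}&&6/5&1/5&2/25&\\
\mathrm{VI}&&1&1/2&1/2&
\end{array}
\]
We need the junctions $\mathrm{I}\to\mathrm{II}\to\mathrm{III}$, $\mathrm{IV}\to\mathrm{V}\to\mathrm{VI}$ and $\mathrm{VI}\to\mathrm{IV}$. At each of them we move the origin so that the value of $r$ is multiplied by $4$. Then $H$ jumps strictly downward, and so does $A$ when the circle is present. Round each corner, keeping $T_{rr}$ and $T_{\varphi\varphi}$ positive. This is done once and for all, up to scaling, and it does not involve $\alpha$.

Let $\ell$ be a smooth positive function which equals the parameter $r$ in each stage away from the junctions, and interpolates in a fixed way across them. Then, whatever the lengths of the stages,
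\begin{equation}\label{eq:uniform}
T_{rr},\,T_{\varphi\varphi}\ge c\ell^{-2},\qquad
\ell\,|(A,B,\Omega)|+\ell^2|(A,B,\Omega)'|+|\ell'|+\ell|\ell''|\le C .
\end{equation}
In our application we shall have $b\le C_1\alpha\ell$, with $C_1$ depending only on the junctions. Completing the square against the $\cot^2s$ term in \eqref{eq:T}, we remove $T_{rs}$ at the cost of $2\alpha(B-\Omega)^2/(1-\alpha)$ in $T_{rr}$. What is left of $T_{ss}$ is at least $(2C_1^{-2}\alpha^{-1}-C)\ell^{-2}$. We now fix $\alpha\in(0,1/4)$ so small that $C_1\alpha\le1$ and
\begin{equation}\label{eq:Tpos}
T[u]\ge c\ell^{-2}h .
\end{equation}

\subsubsection*{The core}
On the half-plane $\{z=x+\sqrt{-1}\,y:y\ge0\}$ take $h=e^{2f}|dz|^2$ and $u=\epsilon y^\alpha$, where $\epsilon>0$ is a constant. Let $\mathcal L=\partial_x^2+\partial_y^2+2\alpha y^{-1}\partial_y$ and $U=e^{2\alpha f/(1-\alpha)}$. A direct computation gives
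\begin{equation}\label{eq:core}
T[u]=-(\mathcal Lf)|dz|^2-\frac{2\alpha}{1-\alpha}df^2+2\alpha(1-\alpha)\Big(\frac{dy}y+\frac{df}{1-\alpha}\Big)^2
\ge-\frac{1-\alpha}{2\alpha}\,\frac{\mathcal LU}{U}\,|dz|^2 .
\end{equation}
So $T[u]>0$ follows from the linear inequality $\mathcal LU<0$, and solutions can be superposed, much as in the Brill--Lindquist construction for scalar curvature.

Let $\nu=2\alpha(1-2\alpha)/(1-\alpha)$. Then $0<\nu<2\alpha$ and
\[
\mathcal L|z|^{-\nu}=-\nu(2\alpha-\nu)|z|^{-\nu-2}<0 .
\]
For $U=|z|^{-\nu}$, polar coordinates give $r=|z|^{2\alpha}/(2\alpha)$, $b=2\alpha r$ and $w=\epsilon|z|^\alpha$. This is Stage VI with $b/r=2\alpha$.

Now take $U=|z-1|^{-\nu}+|z+1|^{-\nu}$. At a small distance $d$ from each pole, cut off the summand belonging to the other pole. The error in $\mathcal LU$ is $O(d^{-2})$, against a negative term of order $d^{-\nu-2}$. At a large radius $d$, cut off the difference $U-2|z|^{-\nu}$. The error is $O(d^{-\nu-4})$. We obtain $U>0$, even in $x$ and in $y$, with $\mathcal LU<0$. Near $\pm1$ and near infinity it describes Stage VI with $b/r=2\alpha$. We fix a compact region bounded by three semicircles in these parts, symmetric under $x\mapsto-x$, and call it the \emph{core}. It will be used up to scaling, with $\ell$ comparable to the scaling factor.

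\subsubsection*{Assembly}
The \emph{neck} consists of Stages I, II, III. The \emph{pants} consist of two equal legs with Stages IV, V, VI, attached to the inner semicircles of the core, and of Stages VI, IV attached to the outer semicircle. Each leg starts with the values of $r,b,w$ at which the neck ends. In Stage II the parameter runs through an interval $[r,Lr]$, with $L$ large. Stage V lasts until $b/r=2\alpha$ holds in the following Stage VI. Every other stage occupies an interval $[r,4r]$. The scaling of the core and the constant $\epsilon$ are determined by the matching.

Let $b_0,w_0$ be the initial values in Stage I, and assume $b_0\le\alpha r$ there. Stage II multiplies $b/r$ by $L^{-1/12}$ and $w$ by $L^{-1/10}$. Stage V multiplies $b/r$ and $w$ by one and the same factor. For large $L$ it can therefore be given the required length, and the factor is at most $C'L^{1/12}$, where $C'$ depends on the initial data but not on $L$. Consequently $b\le C_1\alpha\ell$ throughout, and
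\begin{equation}\label{eq:budget}
w\le Cw_0\ \text{ on the neck},\qquad w\le C''L^{-1/60}\ \text{ on the pants},
\end{equation}
with $C''$ independent of $L$. On the core, $w$ stands for its value at the inner semicircles. Estimate \eqref{eq:budget} is the advance payment described in the introduction. Note also that $\Omega\le B$ in all stages and junctions, so that $w/b\le Cw_0/b_0$ everywhere.

\subsection{Attaching the spheres}
The metric $g[u]$ is singular where $u=0$. Put $\rho=b\sin s$ in the radial stages and $\rho=e^fy$ in the core. These agree on the overlaps. The metric $g[\rho]$ is smooth across the \emph{axis} $\{\rho=0\}$, where the spheres are collapsed to points. With $m=2/(1-\alpha)$ define
\[
W=(\rho^{-m}+u^{-m})^{-1/m},\qquad\mu=(W/\rho)^m=1-(W/u)^m .
\]
In the radial stages
\begin{equation}\label{eq:mu}
\mu=\frac{\sigma^2}{\sigma^2+\sin^2s},\qquad
\frac{1-\mu}{W^2}=\frac1{w^2(\sigma^2+\sin^2s)^\alpha},\qquad\text{where }\sigma=(w/b)^{1/(1-\alpha)}.
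\end{equation}
In the core the same formulas hold with $(y,e^f,\epsilon)$ in place of $(\sin s,b,w)$. Thus $W/\rho$ is smooth and even at the axis and equals $1$ there, so $g[W]$ is smooth.

The function $W$ is concave in $(\rho,u)$, and $d\log W=\mu\,d\log\rho+(1-\mu)\,d\log u$. Hence $\Hess W/W$ and $|\nabla\log W|^2$ are bounded above by the corresponding convex combinations for $\rho$ and $u$. Since $W\le\min(\rho,u)$, it follows that wherever $\Delta(u^2)\le1$,
\begin{equation}\label{eq:softmin}
T[W]\ge\mu T[\rho]+(1-\mu)T[u],\qquad S[W]\ge\mu S[\rho]+\frac{1-\mu}{2W^2}.
\end{equation}

In Stages I, III and IV the number $\sigma$ is constant, and $g[W]=dr^2+a^2d\varphi^2+b^2\mathsf k_\sigma$, with the circle omitted in Stage IV. Here
\[
\mathsf k_\sigma=ds^2+\sin^2s\,(1+\sigma^{-2}\sin^2s)^{\alpha-1}g_{\Sp^2}.
\]
Applying \eqref{eq:softmin} over the base $[0,\pi]$ shows that $\mathsf k_\sigma$ has $\Ric>0$ for every $\sigma$. So the parameter $\sigma^{-2}$ joins $\mathsf k_\sigma$ to the round metric through such metrics. They are all invariant under $\iota$, which is $s\mapsto\pi-s$ combined with a reflection of $\Sp^2$.

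The total space over the neck is the product of an interval with $\Sp^1\times\Sp^3$. The total space $P$ over the pants is a $4$-ball with two balls removed. The map $x\mapsto-x$, combined with the same reflection of $\Sp^2$, is an involution of $P$. It exchanges the legs and restricts to $\iota$ on the outer boundary, and we call it $\iota$ as well.

\begin{lemma}\label{lem:smooth}
There are $\sigma_0,c_0>0$, independent of $L$ and of the initial data, with the following property. If $\sigma=\sigma_0$ in Stage I, then the total spaces over the neck and over the pants carry smooth metrics with $\Ric>0$ and $\Sc\ge c_0w^{-2}$ which equal $g[W]$ near their boundaries. They are invariant under rotations in $\varphi$ and under $\iota$, respectively.
\end{lemma}

\begin{proof}
Since $\alpha<1/2$, the functions $\sin^{2\alpha}s$ and $y^{2\alpha}$ are concave. So $\Delta(u^2)\le Cw^2/\ell^2$, which is small when $\sigma_0$ is small. By \eqref{eq:uniform} and the compactness of the core, $\Ric_{g[\rho]}\ge-C\ell^{-2}$. Now \eqref{eq:Tpos}, \eqref{eq:core}, \eqref{eq:mu} and \eqref{eq:softmin} give, for small $\sigma_0$,
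\begin{equation}\label{eq:almost}
T[W]\ge(c_2-C_2\mu)\,\ell^{-2}h,\qquad S[W]\ge c_2w^{-2}.
\end{equation}
In Stages I, III and IV we have $B=\Omega$. There the $r$ and $\varphi$ entries of $\Ric_{g[\rho]}$ are those of $T[u]$, and its remaining eigenvalue is $2b^{-2}-B'-BH\ge c\ell^{-2}$. So in these stages the term $C_2\mu$ may be omitted, after decreasing $c_2$. Elsewhere it matters only near the axis, and we correct it by a conformal change.

Given $K,\delta>0$, choose a smooth function $E$ on $[0,\infty)$ and $s_0\in(0,1)$ such that
\[
E(s)=\tfrac12Ks^2\ \text{ on }[0,s_0],\qquad 0\le E,E'\le\delta,\qquad E''\ge-\delta,\qquad E'=0\ \text{ on }[1,\infty).
\]
To obtain $E$, let $E'$ rise to a very small height and then fall slowly to $0$. Let $F=F_0+F_1$, where
\[
F_0=\chi_0(r)\,(b/\ell)^2E\big(\min(s,\pi-s)\big),\qquad F_1=\chi_1(x,y)E(y).
\]
Here $\chi_0,\chi_1$ are symmetric cutoffs, fixed up to scaling. The function $\chi_1$ is even in $y$, equals $1$ on the core, and is supported in the core and the adjacent Stages VI. The function $\chi_0$ equals $1$ in Stages II, V, VI and at the junctions. It falls to $0$ within Stages I, III, IV and within the radial collars of the core.

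We estimate $\Hess F$ in the metric $g[W]$. The derivative $\partial_r\log W=\mu B+(1-\mu)\Omega$ is $O(1/\ell)$. The derivative $\partial_s\log W=(\mu+(1-\mu)\alpha)\cot s$ is unbounded, but its product with $\partial_sF_0$ is nonnegative. In the core, $d\log W=\mu\,df+(\mu+(1-\mu)\alpha)\,dy/y$, while $E'\ge0$ and $y^{-1}\partial_y\chi_1$ is bounded. Hence the fiber eigenvalue $\langle\nabla\log W,\nabla F\rangle$ of $\Hess F$ is at least $-C\delta\ell^{-2}$. On the base, \eqref{eq:uniform} and $b\le\ell$ give
\[
\Hess F=\chi_0\ell^{-2}E''\,b^2ds^2+\chi_1E''\,dy^2+O(\delta\ell^{-2}),\qquad|\nabla F|\le C\delta/\ell .
\]
These constants do not depend on $K$, $\delta$, $\sigma_0$ or $L$.

In dimension $d$, which is $4$ or $5$ here,
\[
\Ric_{e^{-2F}g}=\Ric_g+(d-2)(\Hess F+dF^2)+\big(\Delta F-(d-2)|\nabla F|^2\big)g .
\]
So passing from $g[W]$ to $e^{-2F}g[W]$ changes the Ricci tensor by at least $-C\delta\ell^{-2}$ everywhere. The change is at least $(cK-C\delta)\ell^{-2}$ on the neighborhood
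\[
\mathcal U=\{\chi_0=1,\ \min(s,\pi-s)\le s_0\}\cup\{\chi_1=1,\ y\le s_0\}
\]
of the relevant part of the axis. Choose first $K$ with $cK\ge C_2$, and then $\delta$ with $C\delta\le c_2/4$. This fixes $s_0$. Finally choose $\sigma_0$ so small that $C_2\mu\le c_2/2$ at all points that lie neither in $\mathcal U$ nor in Stages I, III, IV. This is possible by \eqref{eq:mu}.

By \eqref{eq:almost} the new metric has $\Ric>0$. Since $F$ is bounded and $w\le\ell$, its eigenvalue on the fibers is at least $c_0w^{-2}$. Hence so is its scalar curvature.
\end{proof}

\subsection{The inductive step}

\begin{proof}[Proof of Theorem \ref{thm:step}]
\emph{Step 1: the neck.} Choose $b_0$ so small that $w_0=\sigma_0^{1-\alpha}b_0$ gives $\Sc>\Lambda+1$ on the neck, by \eqref{eq:budget} and Lemma \ref{lem:smooth}. The round metric $\mathsf k$ of the collar of $N$ can be joined to $b_0^2\mathsf k_{\sigma_0}$ through metrics with $\Ric>0$ and $\Sc>\Lambda$: first shrink it, and then change its shape, decreasing $b_0$ if necessary. Prolong the collar accordingly by Lemma \ref{lem:slow}(1), and continue until $b_0\le\alpha r$. We are now in Stage I, and we attach the neck. Choose $L$ so large that $\Sc>\Lambda+2$ on $P$, again by \eqref{eq:budget} and Lemma \ref{lem:smooth}. From now on $(P,g_P)$ is a fixed compact manifold with $\Ric>0$.

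\emph{Step 2: the circle over the pants.} We need an $\iota$-invariant function $v$ on $P$ with $\Delta v<0$ which, near $\partial P$, depends only on $r$ and has $v'>0$. The harmonic function with value $0$ on the inner boundaries and $1$ on the outer boundary has positive $r$-derivative along $\partial P$, by the Hopf lemma. The same is then true for the solution of $\Delta\psi=-\eps$ with these boundary values, if $\eps>0$ is small. In thin collars, interpolate between $\psi$ and affine functions of $r$ with the same boundary values and small positive slope. This keeps $\partial_r\psi>0$ in the collars. Now $\Delta\psi<0$ at every critical point, so $v=-e^{-\kappa\psi}$ has the required properties for large $\kappa$.

Give $\Sp^1\times P$ the metric $g_P+a^2d\varphi^2$, with $a=a_1(1+\eta v)$. Its Ricci tensor is $\Ric_P-\Hess a/a$ on $P$ and $-\Delta a/a$ on the circle. For small $\eta>0$ it has $\Ric>0$ and $\Sc>\Lambda+1$, for any $a_1>0$.

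\emph{Step 3: gluing.} Near the end of the neck and near each inner boundary of $\Sp^1\times P$, the metric has the form $dr^2+a^2d\varphi^2+b^2\mathsf k_\sigma$. The Ricci tensor of such a metric consists of the blocks
\[
-(A+3B)'-A^2-3B^2,\qquad-A'-A(A+3B),\qquad b^{-2}\Ric_{\mathsf k_\sigma}-B'-B(A+3B).
\]
The functions $b$ and $\sigma$ match smoothly, and we choose $a_1$ so that $a$ is continuous. For small $\eta$ the function $A$ jumps downward. Round this corner by changing $A$ alone. The last block is affine in $A$, so it stays positive, and the bound $\Sc>\Lambda+1$ is an inequality of the kind treated in Section \ref{subsec:deform}.

Let the generator of $\Z_{2q}$ act on $\Sp^1\times P$ by $(\varphi,p)\mapsto(\varphi+\pi/q,\iota p)$. This action is free. Attach one copy of the prolonged $N$ to the first leg as just described, and use the generator to attach a second copy to the other leg. The square of the generator is $\varphi\mapsto\varphi+2\pi/q$, so the action extends freely over the two copies in the required way. The resulting manifold is simply connected by van Kampen's theorem, because the circle factor is null-homotopic in $N$.

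\emph{Step 4: the new end.} Near the outer boundary the metric again has the form $dr^2+a^2d\varphi^2+b^2\mathsf k_\sigma$, with $A,B>0$. The cross-section $b^2\mathsf k_\sigma$ has scalar curvature at least $cw^{-2}$, by \eqref{eq:mu} and \eqref{eq:softmin}. We may assume that $L$ was chosen so that this exceeds $\Lambda+2$. Continue with $A=1/(2r)$ and $B=0$, starting from a very large value of $r$. Both $A$ and $B$ jump downward, so the corner can be rounded with $\Ric>0$ and $\Sc>\Lambda+1$.

Now use Lemma \ref{lem:slow}(1) to shrink the cross-section and make it round, through $\iota$-invariant metrics with $\Ric>0$ and $\Sc>\Lambda+1$. Finally apply Lemma \ref{lem:slow}(2), and cut off far out. This is the block $N'$.
\end{proof}

\section{The fundamental group theorems}\label{sec:proofs}

We begin with the example.

\begin{proof}[Proof of Theorem \ref{thm:five}]
Give $\R^2$ a rotationally symmetric metric of positive curvature which has the form $dr^2+a_0^2r\,d\varphi^2$ outside a compact set. One obtains it by continuing a spherical cap and rounding the corner. The product of a large disc in this surface with the unit sphere $\Sp^3$ is a block $N_0$ of order $1$, with $\Sc>1$ and $\Lambda(N_0)>1$.

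Theorem \ref{thm:step} produces blocks $N_j$ of order $2^j$. The quotients $M_j=N_j/\Z_{2^j}$ form an increasing sequence of compact Riemannian manifolds with $\Ric>0$. Moreover $\dist(M_j,\partial M_{j+1})\ge1$, and $\Sc>j+1$ on $M_{j+1}\setminus M_j$. So $M=\bigcup_jM_j$ is complete and has the stated curvature properties. As the blocks are simply connected, the map $\pi_1(M_j)\to\pi_1(M_{j+1})$ is the inclusion $\Z_{2^j}\to\Z_{2^{j+1}}$. The direct limit is $\Z[\frac12]/\Z$.
\end{proof}

For the remaining proofs, let $\Gamma=\pi_1(M)$ act on the universal cover $\widetilde M$, and let $\tilde p$ be a lift of $p$.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that $\Gamma$ is infinite. Choose a regular point of the given asymptotic cone, points $q_i\in M$ converging to it, and lifts $\tilde q_i$ with $\dist(\tilde q_i,\tilde p)\le Cr_i$. Fix $t\in(0,1)$ and any $J$ elements of $\Gamma$.

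For large $i$ these elements move $\tilde q_i$ within a ball of radius $3Cr_i$, which is covered by $C(t)$ balls of radius $tr_i/2$. So at least $J/C(t)$ elements of $\Gamma$ move $\tilde q_i$ by at most $tr_i$. Translating a Dirichlet domain, we also get $\vol B_{2r_i}(\tilde p)\ge J\vol B_{r_i}(p)$ for large $i$. By the Bishop--Gromov inequality, $\vol B_{tr_i}(\tilde q_i)\ge cJt^nr_i^{n-4}$.

Since $J$ is arbitrary, a diagonal argument with $t\to0$ gives scales $s_i\to\infty$ such that $(s_i^{-1}M,q_i)\to\R^k$ for some $k\ge n-2$, such that $\vol B_{s_i}(\tilde q_i)\ge s_i^{n-4}$, and such that the sets
\[
\Gamma_i=\{\gamma\in\Gamma:\dist(\gamma\tilde q_i,\tilde q_i)\le s_i\}
\]
have cardinality tending to infinity.

Let $(s_i^{-1}\widetilde M,\tilde q_i,\Gamma)\to(Y,y,G)$, so that $Y/G=\R^k$. Lifting lines and using the splitting theorem, we get $Y=\R^k\times Y'$, with $G$ acting trivially on the first factor. By Lemma \ref{lem:drop}, $k=n-2$ and $Y'$ is a point. Hence $G$ is trivial. It follows that all elements of $\Gamma_i$ move $\tilde q_i$ by $o(s_i)$, and therefore that $\Gamma_i$ is a finite group for large $i$. Theorem \ref{thm:fiber} gives $|\Gamma_i|\le2$, a contradiction.
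\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:harmonic}]
Every asymptotic cone of $M$ splits $\R^{n-2}$ by \cite{CCM}. By Lemma \ref{lem:drop} it equals $\R^{n-2}$, and by the splitting theorem its limit measure is a multiple of Lebesgue measure. So $\vol B_{2r}(p)/\vol B_r(p)\to2^{n-2}$, and $\vol B_r(p)\ge r^{n-4}$ for large $r$. The last paragraph of the previous proof now applies with $q_i=p$ and any $s_i\to\infty$. The sets $\Gamma_i$ have at most two elements, and they exhaust $\Gamma$.
\end{proof}

The splitting statement in Theorem \ref{thm:four} follows from Theorem \ref{thm:volume} by standard arguments. We give them in all dimensions, since they also settle the splitting problem for $b_1(M)=n-3$ raised in the closing remark of \cite{Zhu}. Let a group $\Pi$ act freely and properly by isometries on a manifold $\hat M$ as in Theorem \ref{thm:volume}, with open quotient $M'$, and let $\hat p$ project to $p'$. Put $\Pi(R)=\{\gamma:\dist(\gamma\hat p,\hat p)\le R\}$. Counting Dirichlet domains as in \cite{And} gives
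\begin{equation}\label{eq:count}
|\Pi(R)|\cdot\vol B_R(p')\le\vol B_{2R}(\hat p)\le CR^{n-2}.
\end{equation}
Since $M'$ has at least linear volume growth, $|\Pi(R)|\le CR^{n-3}$ for $R\ge1$.

\begin{proposition}\label{prop:split}
In this situation let $\Pi=\Z^b$. Then $b\le n-3$, and if $b=n-3$, the universal cover of $\hat M$ splits $\R^{n-3}$.
\end{proposition}

\begin{proof}
We have $|\Pi(R)|\ge cR^b$, so $b\le n-3$. Suppose equality holds. Then $M'$ has linear volume growth by \eqref{eq:count}.

The stable length $\|\gamma\|=\lim_j\dist(\gamma^j\hat p,\hat p)/j$ extends to a seminorm on $\R^b$, and
\[
\|\gamma\|\le\dist(\gamma\hat p,\hat p)\le\|\gamma\|+o(|\gamma|).
\]
It is a norm, for otherwise $|\Pi(R)|/R^b\to\infty$. For a linear functional $\xi\le\|\cdot\|$, the function
\[
\theta(x)=\inf_\gamma\big(\xi(\gamma)+\dist(x,\gamma\hat p)\big)
\]
is finite and $1$-Lipschitz, and $\theta(\gamma x)=\theta(x)+\xi(\gamma)$. So $d\theta$ descends to $M'$.

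On $B_R(p')$, add to $d\theta$ the differential of a function with zero boundary values so as to minimize the energy. The result is a harmonic form $Y_R$ with $\avg|Y_R|^2\le1$. Since $|Y_R|^2$ is subharmonic, $|Y_R|\le C(n)$ on $B_{R/2}(p')$ by the mean value inequality \cite{LS}. In the limit we obtain a bounded harmonic form $Y$ with the periods of $d\theta$. A manifold of linear volume growth is parabolic, so $|Y|$ is constant, and $Y$ is parallel by Bochner's formula. Varying $\xi$ gives $b$ independent parallel forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Suppose that $\Gamma$ is infinite. By Theorem \ref{thm:finite}, every asymptotic cone of $M$ has essential dimension $1$. By \cite{KL} it is therefore $I_a=([-a,\infty),0)$ for some $a\in[0,\infty]$, where $I_\infty=\R$. Choose $a(r)\in[0,\infty]$ so that the pointed Gromov--Hausdorff distance from $(r^{-1}M,p)$ to $I_{a(r)}$ tends to $0$ as $r\to\infty$.

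We claim that only $a=0$ and $a=\infty$ can occur as cones. By compactness, if $r$ is large and $a(r)\ge1$, then $a(r')\ge1$ for all $r'\in[r/4,r/2]$. The set of cones is closed under rescaling. So if some cone has $a>0$, then $a(r)\ge1$ for arbitrarily large $r$, and hence for all large $r$. Then every cone has $a\ge1$, and by rescaling every cone has $a=\infty$. This proves the claim.

Thus the base point of every asymptotic cone is a pole. By Sormani's pole group theorem \cite{Sor}, $\Gamma$ is finitely generated. By \eqref{eq:count} it has linear growth, and so it is virtually $\Z$. Finally, Proposition \ref{prop:split}, applied to an infinite cyclic subgroup, shows that $\widetilde M$ splits a line.
\end{proof}

\end{document}
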